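\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}

\title{Resolution of singularities for orders on arithmetic surfaces}
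\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every central simple algebra over the function field of an excellent surface has a projective birational model on which all its maximal orders have global dimension two. There is no hypothesis on the degree, the residue fields or the characteristic. In particular, the ramification may be wild, as it typically is on surfaces proper over $\bZ$. This is the analogue for orders of Lipman's desingularisation theorem. In the same generality, we show that terminal resolutions exist, that terminal orders have global dimension two, and that Castelnuovo contraction and Zariski factorisation hold. As a consequence we obtain minimal regular models for division algebras over curves over number fields.
\end{abstract}

\maketitle

\section{Introduction}

The theory of arithmetic surfaces rests on two theorems. By Lipman \cite{Lip78}, every excellent surface has a regular model, and by Castelnuovo's criterion, superfluous curves on a regular model can be contracted without losing regularity. Both hold in every residue characteristic, which is why they apply to surfaces proper over $\bZ$. In this paper we prove both theorems, in the same generality, when the function field is replaced by a central simple algebra.

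More precisely, let $X$ be an excellent surface with function field $K$, and let $A$ be a central simple $K$-algebra with Brauer class $\beta$. A maximal order in $A$ on a normal model $Y$ of $X$ is a noncommutative normal surface. The resolution problem asks for a $Y$ on which such an order has global dimension two. Chan and Ingalls \cite{CI05} solved it over an algebraically closed field of characteristic prime to $\deg A$. They attach a canonical divisor $K_{Y,\beta}$ to each model, use discrepancies to define terminal models, and prove that these exist and that their maximal orders have global dimension two. For surfaces with finite residue fields, they construct terminal resolutions in \cite{CI21}, provided the order of $\beta$ is prime to all residue characteristics. When moreover the index is a prime $>5$, they classify the terminal points, and in \cite{CI24} they deduce global dimension two, given enough roots of unity. In characteristic zero, De Deyn \cite{DD} resolves orders in any dimension by Azumaya algebras on stacks.

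All these results concern tame ramification. Once the ramification divisor has normal crossings, the associated log pair is log terminal, and toric methods or root stacks apply. However, every prime is a residue characteristic of a surface proper and flat over $\bZ$, so there the coprimality hypothesis excludes all $\beta\neq0$. The difficulty is a real one. For a wild class, the boundary in $K_{Y,\beta}$ comes from the different and its coefficients can exceed one, already for a quaternion algebra over $\bQ(x)$ (Example~\ref{eg:wild}). Our main theorem removes the hypothesis. The terms are defined in Section~\ref{sec:canonical}.

\begin{theorem}\label{thm:main}
Let $X$ be an integral separated excellent noetherian scheme of dimension two, and let $A$ be any central simple algebra over its function field, with Brauer class $\beta$. There is a projective birational morphism $Y\to X$, with $Y$ normal, such that $\beta$ is terminal on $Y$ and every maximal $\cO_Y$-order in $A$ has global dimension two. Any two of these orders are Zariski locally conjugate.
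\end{theorem}

Any order in $A$ on $X$ generates an order on $Y$, which lies in a maximal one, so the theorem resolves arbitrary orders. The next result gives the accompanying birational theory. Its first part extends the global dimension theorems of \cite{CI05,CI24} to all Brauer classes.

\begin{theorem}\label{thm:mmp}
Let $Y$ be a surface and $\beta$ any Brauer class over its function field.
\begin{enumerate}
\item If $\beta$ is terminal at $y\in Y$, then every maximal $\cO_{Y,y}$-order of class $\beta$ has global dimension two.
\item Suppose $\beta$ is terminal on $Y$, and $Y$ is projective over an excellent affine scheme $S$ with a dualising complex. Let $E$ be a curve in a closed fibre with $E^2<0$ and $K_{Y,\beta}.E<0$. Then $E$ can be contracted to give a surface projective over $S$ on which $\beta$ is terminal.
\item Every birational $S$-morphism between two such terminal surfaces is a composite of these contractions.
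\end{enumerate}
\end{theorem}

This yields a noncommutative version of the minimal regular models of Lichtenbaum and Shafarevich.

\begin{corollary}\label{cor:minimal}
Let $S$ be the spectrum of an excellent Dedekind domain, for example a ring of algebraic integers. Let $C$ be a regular projective curve over its fraction field, and $\beta\in\operatorname{Br}K(C)$ a class with $\deg K_{C,\beta}\geq0$. Among the normal projective $S$-models of $C$ on which $\beta$ is terminal, there is a unique one which is dominated by all the others. Its maximal orders have global dimension two, and its canonical divisor is nef over $S$.
\end{corollary}

We do not classify wild ramification or write down presentations of orders. Instead, we restrict an order to a curve $E$ and define a number $\varepsilon_x(E)$ which measures how singular the restriction is at a point $x$. The restriction is self-dual, and this forces the sign of $\varepsilon_x(E)$ to detect whether it is hereditary (Section~\ref{sec:adjunction}). Riemann-Roch on exceptional curves, together with a bound on value groups from Section~\ref{sec:good}, shows that finitely many point blowups make all the restrictions hereditary (Section~\ref{sec:bad}). The remaining points behave like Hirzebruch-Jung singularities, and in Section~\ref{sec:resolve} we resolve them using valuations constructed on the division algebra. Contraction is treated in Section~\ref{sec:contract}.

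Several ideas have precedents. The two-step plan is that of Jung's method. Lifting heredity across a normal element is taken from \cite[\S2]{CI24}. The number $\varepsilon$ is modelled on the different in log adjunction \cite[Chapter~4]{Kol} and on the slopes of the different function of \cite{CTT}. The descent in Section~\ref{sec:bad} is in the spirit of Kato's cleaning of rank one characters by blowups \cite{Kat}.

\section{The canonical divisor of a wildly ramified order}\label{sec:canonical}

In this section, we define canonical divisors for arbitrary Brauer classes, introduce the form of regularity that we will prove, and record two degree computations. General references for orders are \cite{AG,Rei}.

A {\em surface} is a normal integral separated excellent noetherian scheme of dimension two with a dualising complex. The last condition is no restriction for Theorem~\ref{thm:main}, since it holds on a resolution of $X$. A {\em curve} on it is a prime divisor, a {\em point} is a point of codimension two, and a {\em model} is a projective birational morphism from another surface. Canonical divisors on models, and on surfaces projective over a base, are always chosen compatibly using $f^!$. Whenever we compare lengths $\ell$, Euler characteristics or intersection numbers, everything lies over one point of a base, and lengths are computed over the local ring of that point.

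Fix a Brauer class $\beta$ of index $n_0$ over the function field $K$ of a surface $Y$. Let $\Lambda$ be a maximal order in an algebra $A$ of class $\beta$ and degree $n$. Modules are coherent right modules, and reflexivity refers to $\cO_Y$. If $M\ne0$ is reflexive, then $\sEnd(M)$ is a maximal order of class $\beta$, and $\sHom(M,-)$ is an equivalence between the categories of reflexive modules. All maximal orders of class $\beta$ arise in this way.

Let $J_E$ be the radical of the localisation $\Lambda_E$ at a curve $E$. It is principal on both sides, $\Lambda_E/J_E$ is simple, and all two-sided fractional ideals are powers of $J_E$. Define $e_E\geq1$ and $d_E\geq0$ by
$$\mathfrak m_E\Lambda_E=J_E^{e_E},\qquad \{u\in A\mid \operatorname{Trd}(u\Lambda_E)\subseteq\cO_{Y,E}\}=J_E^{-d_E}.$$
These depend only on $\beta$ and the valuation $\ord_E$, and $e_E$ divides $n_0$. We put
$$\bar E=\frac1{e_E}E,\qquad K_{Y,\beta}=K_Y+\sum_E d_E\bar E.$$
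The same formula defines $K_{C,\beta}$ on a regular curve. In the tame case $d_E=e_E-1$, so this is the canonical divisor of \cite{CI05,CI21}.

\begin{example}\label{eg:wild}
Let $A$ be the quaternion algebra over $\bQ(x)$ with $i^2=2$, $j^2=x$, and let $E\subset\mathbb P^1_{\bZ}$ be the fibre at $2$. In $\cO_E':=\bZ[x]_{(2)}\langle i,j\rangle$, the element $i$ is normal and the quotient by it is the field $\mathbb F_2(\sqrt x)$, so this order is maximal. Its trace dual is $i^{-3}\cO_E'$. Thus $E$ has boundary coefficient $3/2$.
\end{example}

For $D=\sum a_E\bar E$ with $a_E\in\bZ$, and a reflexive module $M$, let $M(D)$ be the reflexive module with localisations $M_EJ_E^{-a_E}$. These twists commute with the equivalences above. The reduced trace gives a bimodule isomorphism
\begin{equation}\label{eq:omega}
\sHom_{\cO_Y}(\Lambda(D),\omega_Y)\simeq\Lambda(K_{Y,\beta}-D).
\end{equation}
For $u\in A^\times$ write $\dv u=\frac1n\dv\Nrd u$. If $\Lambda(D)_x=\theta\Lambda_x$, then $\dv\theta=-D$ near $x$. Moreover $\theta$ normalises $\Lambda_x$, since the left order of $\Lambda(D)$ is $\Lambda$.

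\begin{definition}
Let $x\in Y$ be a point.
\begin{enumerate}
\item The {\em discrepancy} of a curve $F$ on a model $f\colon Y'\to Y$ is its coefficient in $K_{Y',\beta}-f^*K_{Y,\beta}$, where $f^*$ is Mumford's numerical pullback. We say $\beta$ is {\em terminal} at $x$ if all curves over $x$ have positive discrepancy.
\item We say $\beta$ is {\em regular} at $x$ if any two reflexive $\Lambda_x$-modules of the same rank are isomorphic.
\end{enumerate}
\end{definition}

Regularity does not depend on $\Lambda$, and for $\beta=0$ it is the usual notion.

\begin{lemma}\label{lem:regular}
Suppose $\beta$ is regular at $x$. Then reflexive $\Lambda_x$-modules are projective, $\Lambda_x$ has global dimension two, and all maximal $\cO_{Y,x}$-orders in $A$ are conjugate. Each $\Lambda(D)_x$ is principal, and $n_0D$ is Cartier at $x$.
\end{lemma}
\begin{proof}
If $M$ is reflexive, then $M^{n^2}\simeq\Lambda_x^{\rk M}$, so $M$ is projective. Second syzygies are reflexive, so the global dimension is at most two, and it equals two as $\Lambda_x$ has depth two. If $\Lambda'$ is another maximal order, then $(\Lambda'\Lambda_x)^{**}=u\Lambda_x$ for some $u$, whence $\Lambda'=u\Lambda_xu^{-1}$. Finally $\Lambda(D)_x\simeq\Lambda_x$, and we take the reduced norm of a generator when $n=n_0$.
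\end{proof}

When a curve $E$ is understood, we write $\bar M=M/M(-\bar E)$. This is a torsion-free sheaf on $E$. In particular, $\bar\Lambda$ is an order on $E$ in the simple algebra $V=\Lambda_E/J_E$, which has dimension $n^2/e_E$ over $K(E)$. For two $\cO_{E,x}$-lattices in the same vector space, put $[Q:Q']=\ell(Q/Q'')-\ell(Q'/Q'')$, where $Q''$ is a common sublattice.

\begin{lemma}\label{lem:index}
Let $u\in\Lambda_E^\times$, and let $Q$ be an $\cO_{E,x}$-lattice of rank $\rho$ in a left $V$-module. Then $[Q:uQ]=\rho\,(\dv u.E)_x$. The same holds for right modules.
\end{lemma}
\begin{proof}
The index is the order at $x$ of the determinant of $u$. As $V$ has a unique simple module, this order is proportional to $\rho$. The constant can be computed on $\Lambda_E/\mathfrak m_E\Lambda_E$, which is filtered by $V$-modules. There the dimension is $n^2$ and the determinant is $(\Nrd u)^n|_E$.
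\end{proof}

\begin{lemma}\label{lem:degree}
Suppose $E$ is projective over a field, and $M$ is a reflexive module which is locally isomorphic to $\Lambda$ along $E$. There is a constant $c_M$ such that
$$\chi(\sHom_\Lambda(M,Q))=\chi(Q)+c_M\rk Q$$
for all $\bar\Lambda$-modules $Q$, with the rank taken over $\cO_E$. If $M=\Lambda(-D)$, then $c_M=D.E$.
\end{lemma}
\begin{proof}
The functor is exact and preserves the lengths of torsion sheaves, so we may suppose $Q$ is torsion-free. Embed $M$ in $A$ so that $M_E=\Lambda_E$, and write $M_x=u_x\Lambda_x$. Then $\Hom(M_x,Q_x)=Q_xu_x^{-1}$, so Lemma~\ref{lem:index} gives the formula with $c_M=\sum_x(\dv u_x.E)_x$. If the embedded module is $u\Lambda(-D)$, this sum is $(\dv u+D).E=D.E$.
\end{proof}

\section{Adjunction along a boundary curve}\label{sec:adjunction}

We now introduce the local invariant which controls the resolution. By \cite{Lip78} and embedded resolution of curves, we may impose the following until the end of Section~\ref{sec:resolve}.

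\begin{assumption}
The surface $X$ is regular, and $B_X$ is a simple normal crossing divisor containing every curve at which the maximal orders of class $\beta$ are not Azumaya.
\end{assumption}

For a model $Y$ of $X$, let $B_Y$ be the union of the strict transform of $B_X$ with all exceptional curves. We need three facts. First, $Y$ has rational singularities, so it is $\bQ$-factorial \cite[1.2, 17.1]{Lip69}. Second, every curve $G$ over a point of $Y$ has an {\em extraction}, that is, a model $Y'\to Y$ whose only exceptional curve is $G$. It is obtained from any resolution containing $G$ by contracting the other exceptional curves \cite[12.1, 27.1]{Lip69}, and $-G$ is relatively ample. Third, each component $E$ of $B_Y$ is unibranch. Indeed, dominate $Y$ by a sequence of point blowups of $X$. There the transform of $E$ is regular and the boundary is a tree locally over $X$, so a connected fibre over $Y$ meets it at most once.

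Let $B\leq B_Y$ be a reduced divisor. We take $B=B_Y$ unless stated otherwise, and put
$$\bar B=\sum_{E\subseteq B}\bar E,\qquad L=K_{Y,\beta}+\bar B.$$
Call a maximal order $\Lambda$ of class $\beta$ {\em balanced} if $\Lambda(D)$ is locally principal for all $D$ in the group generated by $K_{Y,\beta}$ and the $\bar E$ with $E\subseteq B_Y$. Such orders exist. The Cartier divisors have finite index in this group, so take any maximal order $\Lambda_0$, and let $M$ be the sum of the $\Lambda_0(D)$ over coset representatives. Then $M(D)$ is locally isomorphic to $M$, so $\sEnd(M)$ is balanced.

Let $\Lambda$ be balanced of degree $n$, and let $x$ be a point of a component $E$ of $B$. Hats denote completion at $x$. Choose a generator $t$ of $\Lambda(-\bar E)_x$ and put
$$\Omega=\hat\Lambda/t\hat\Lambda.$$
By excellence, $\hat\cO_{E,x}$ is a domain and $\Omega$ is an order in a semisimple algebra $\hat V$, whose simple factors we call {\em blocks}. Also $\hat\Lambda$ is hereditary in codimension one. Conjugation by $t$ permutes the blocks cyclically, as in \cite[Appendix]{CI24}. Otherwise a $t$-stable central idempotent would lift to a non-trivial central idempotent in the completion of $\hat\Lambda$ at the generic point of $E$, which is a prime ring. As $t^{e_E}$ acts on $V$ by an inner automorphism, there are at most $e_E$ blocks.

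\begin{definition}
Let $\Omega^{\max}$ be a maximal order containing $\Omega$. We put
$$\delta_x(E)=\frac{\ell(\Omega^{\max}/\Omega)}{n^2},\qquad b_x(E)=\frac{\ell(\Omega^{\max}/\rad\Omega^{\max})}{n^2},$$
$$\varepsilon_x(E)=2\delta_x(E)-b_x(E)+((\bar B-\bar E).\bar E)_x.$$
\end{definition}

All maximal orders in $\hat V$ are conjugate, and so have relative index zero. Hence the choice of $\Omega^{\max}$ does not matter.

\begin{proposition}\label{prop:change}
These numbers do not depend on the balanced order. Let $f\colon Y'\to Y$ be a model, with a boundary $B'$ containing the strict transform $E'$ of $E$, and let $x'\in E'$ lie over $x$. Put $L'=K_{Y',\beta}+\bar B'$. Then $b_{x'}(E')=b_x(E)$ and
$$\varepsilon_{x'}(E')=\varepsilon_x(E)+((L'-f^*L).\bar E')_{x'}.$$
\end{proposition}
\begin{proof}
Let $\Lambda,\Lambda'$ be any balanced orders on $Y,Y'$. Passing to matrix algebras and conjugating does not affect the numbers, so we may suppose that $\Lambda_E=\Lambda'_{E'}$. The statement about $b$ follows.

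Write $Q^*=\sHom(Q,\omega_E)=\mathcal Ext^1_Y(Q,\omega_Y)$ for a torsion-free sheaf $Q$ on $E$. By (\ref{eq:omega}),
\begin{equation}\label{eq:selfdual}
\bar\Lambda^*=\Lambda(K_{Y,\beta}+\bar E)/\Lambda(K_{Y,\beta}).
\end{equation}
The same holds on $Y'$. By duality for the finite map $E'\to E$, both duals may be computed on $E$, as lattices in $V^*$. Let $\theta$ generate $\Lambda(K_{Y,\beta}+\bar E)$ at $x$, and let $\theta'$ be the corresponding generator at $x'$. Then $\theta'=\theta u$ with $u\in\Lambda_E^\times$, and near $x'$ we have
$$\dv u=f^*(K_{Y,\beta}+\bar E)-(K_{Y',\beta}+\bar E').$$
Duality and Lemma~\ref{lem:index} give
$$[\bar\Lambda':\bar\Lambda]=[\bar\Lambda^*:\bar\Lambda'^*]=[\bar\Lambda:u\bar\Lambda']=[\bar\Lambda:\bar\Lambda']+n^2(\dv u.\bar E')_{x'}.$$
Thus $2\delta_x(E)-2\delta_{x'}(E')=(\dv u.\bar E')_{x'}$. Adding the boundary terms and using the projection formula gives the result. Independence is the case where $f$ is the identity.
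\end{proof}

\begin{proposition}\label{prop:adjunction}
Let $G\subseteq B$ be exceptional over $X$. There is a number $\chi_G$ such that
$$L.\bar G=-2\chi_G+\sum_{y\in G}\bigl(\varepsilon_y(G)+b_y(G)\bigr)$$
and $\chi_G\leq b_y(G)$ for all points $y\in G$. If equality holds at $y$, then there is only one block at $y$.
\end{proposition}
\begin{proof}
Restrict $\Lambda$ to $G$. Serre duality, (\ref{eq:selfdual}) and Lemma~\ref{lem:degree} give
$$-\chi(\bar\Lambda)=\chi(\bar\Lambda^*)=\chi(\bar\Lambda)+n^2(K_{Y,\beta}+\bar G).\bar G.$$
Define $n^2\chi_G$ to be the Euler characteristic of a maximal $\cO_G$-order containing $\bar\Lambda$. Then $\chi(\bar\Lambda)/n^2=\chi_G-\sum\delta_y(G)$, which proves the formula. Note that almost all its terms vanish.

All maximal orders in $V$ have the same Euler characteristic, since their local relative indices are zero. We may therefore use $M_r(\mathcal A)$, where $\mathcal A$ is a maximal order in a division ring. Now $H^0(\mathcal A)$ is a finite dimensional domain, hence a division ring, so it embeds in $\mathcal A_y/\rad\mathcal A_y$. Therefore
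$$\chi(\mathcal A)\leq\ell(H^0(\mathcal A))\leq\ell(\mathcal A_y/\rad\mathcal A_y).$$
In the case of equality, $\mathcal A_y/\rad\mathcal A_y$ is a division ring, so there is one block.
\end{proof}

Call $x$ {\em free} if it lies on exactly one component of $B$, and a {\em node} if it lies on exactly two. At a node $x\in E\cap F$, we let $s$ be a generator of $\Lambda(-\bar F)_x$. The next result is our substitute for inversion of adjunction.

\begin{proposition}\label{prop:sign}
\begin{enumerate}
\item The order $\Omega$ is hereditary if and only if $2\delta_x(E)<b_x(E)$. In this case $2\delta_x(E)-b_x(E)=-b_x(E)/m$, where $m$ is the number of simple $\Omega$-modules in each block.
\item At a node $x\in E\cap F$ we have $\varepsilon_x(E)\geq0$, with equality if and only if $\rad\hat\Lambda=(s,t)$. In particular, $\varepsilon_x(E)=0$ if and only if $\varepsilon_x(F)=0$, and then $\Omega$ is hereditary.
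\end{enumerate}
\end{proposition}
\begin{proof}
Let $H\supseteq\Omega$ be the hereditary hull of Lemma~\ref{lem:hull}, and put $\lambda=\ell(H/\rad H)$. By (\ref{eq:selfdual}) we have $\Omega^*=\theta\Omega$, and so $H^*=\theta\mathfrak c$, where $\mathfrak c=\{u\in\hat V\mid uH\subseteq\Omega\}$. Conjugation by $\theta$ induces an automorphism of $\Omega$, hence of $H$. It follows that $\mathfrak c$ is a two-sided ideal of $H$, and it is invertible because $H^*$ is. It is also stable under conjugation by $t$, which is transitive on blocks. By Lemma~\ref{lem:hereditary}, $\mathfrak c=(\rad H)^c$ for an integer $c\geq0$, and $c=0$ exactly when $\Omega=H$.

Duality gives $\ell(H/\Omega)=\ell(\Omega/\mathfrak c)$, so $2\ell(H/\Omega)=c\lambda$. Lemma~\ref{lem:hereditary}(3) now yields
$$n^2\bigl(2\delta_x(E)-b_x(E)\bigr)=(c-1)\lambda.$$
This is negative exactly when $\Omega$ is hereditary. In that case $\rad\Omega\simeq\Omega^*\simeq\Omega$ as right modules, so $\lambda=n^2b_x(E)/m$ by Lemma~\ref{lem:hereditary}(2),(4). This proves (1).

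At a node, $s$ normalises $\Omega$ and $H$, and Lemma~\ref{lem:index} gives $\ell(H/sH)=n^2(\bar F.\bar E)_x>0$. The invertible ideal $sH$ is $t$-stable, so it equals $(\rad H)^{c'}$ with $c'\geq1$. Hence $n^2\varepsilon_x(E)=(c+c'-1)\lambda\geq0$. Equality means that $\Omega$ is hereditary with radical $s\Omega$. An order with invertible radical is hereditary, so this is equivalent to $\rad\hat\Lambda=(s,t)$.
\end{proof}

\begin{definition}
A free point $x\in E$ is {\em good} if $\varepsilon_x(E)<0$, and a node is {\em good} if $\varepsilon_x(E)=0$. Other free points and nodes are {\em bad}. At a good point, the integer $m$ above is the {\em type} along $E$. A good point is {\em very good} if it has type one along some component of $B$, that is, if the corresponding $\Omega$ is maximal.
\end{definition}

By Proposition~\ref{prop:sign}, at a good node $x\in E\cap F$ of type $m$ along $E$ we have
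\begin{equation}\label{eq:node}
(\bar E.\bar F)_x=b_x(E)/m.
\end{equation}

\section{Local structure at good points}\label{sec:good}

In this section, we attach to a good point a rank two lattice, which plays the role of the character lattice of a toric singularity. Let $R=\hat\cO_{Y,x}$, with fraction field $\hat K$.

We use the following observation repeatedly. Suppose $\Sigma$ is a reflexive $R$-order, with a regular normal element $t$ in its radical such that $\Sigma/t\Sigma$ is a hereditary order. Then {\em every reflexive $\Sigma$-module $M$ is projective, and is determined by $M/Mt$}. Indeed, $M/Mt$ has positive depth, so it is projective over $\Sigma/t\Sigma$. A projective cover of $M$ is then an isomorphism modulo $t$. Since $t$ is regular on $M$, its kernel vanishes by Nakayama's lemma.

\begin{proposition}\label{prop:verygood}
If $x$ is very good, then $\beta$ is regular at $x$.
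\end{proposition}
\begin{proof}
Let $M,N$ be reflexive $\Lambda_x$-modules of the same rank, and choose $E$ so that $\Omega$ is maximal. Since $V$ is simple, $\bar M$ and $\bar N$ have isomorphic generic fibres. Lattices over $\Omega$ are determined by their generic fibres, so $\hat M\simeq\hat N$ by the observation. Hence $M\simeq N$.
\end{proof}

The following criterion will be used to recognise very good points. Its hypotheses involve only reflexive modules and their twists, so they can be checked using any maximal order of class $\beta$.

\begin{lemma}\label{lem:recognise}
Let $x\in E\subseteq B$ be a point with $g$ blocks, and let $P$ be a reflexive $\hat\Lambda$-module such that
\begin{enumerate}
\item the generic fibre of $\bar P$ is a simple $\hat V$-module, and the image of $\End P$ in its endomorphism ring is the maximal order;
\item $P(-g\bar E)\simeq P$;
\item $P$ is a generator at every height one prime of $R$ other than $E$.
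\end{enumerate}
Put $M=\bigoplus_{j=0}^{g-1}P(-j\bar E)$. Then every indecomposable reflexive module is one of these $g$ summands, $\hat\Lambda$ is Morita equivalent to $\End M$, and $\Omega$ is maximal.
\end{lemma}
\begin{proof}
The generic fibre of $\bar M$ contains each simple $\hat V$-module exactly once. So $M$ is a progenerator in codimension one, and $\Hom(M,-)$ is an equivalence onto the reflexive modules over $\Sigma=\End M$. By (2), the ideal $\Hom(M,M(-\bar E))$ is generated by a normal element. The quotient of $\Sigma$ by it is an order in a product of $g$ division rings, and is maximal by (1). Thus all reflexive $\Sigma$-modules are projective, which gives the first claim. As $\hat\Lambda$ is a generator at $E$, it contains all $g$ summands. The other claims follow.
\end{proof}

Now let $x\in E$ be good, with type $m$ and $g$ blocks. Let $W$ be the simple $A\otimes\hat K$-module, and $\cD=\End W$, a division ring of degree at most $n_0$ acting on the left. There are $mg$ indecomposable $\Omega$-lattices. They all have the same rank, since $t$ is transitive on blocks. Hence there are $mg$ indecomposable reflexive $\hat\Lambda$-modules, all of the same rank. A reflexive lattice in $W$ is indecomposable, so all of them are lattices in $W$.

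There are two commuting permutations of their isomorphism classes. The first, $\sigma$, sends $P$ to the projective cover of $\rad(P/Pt)$, and cycles the $m$ classes in each block. The second, $\tau$, sends $P$ to $Pt$, and cycles the blocks. So $\bZ^2$ acts transitively by $(i,j)\mapsto\sigma^i\tau^j$, and the stabiliser has the form
\begin{equation}\label{eq:Gamma}
\Gamma=\bZ(m,0)+\bZ(-a,g),\qquad 1\leq a\leq m.
\end{equation}
We call $(m,g,a)$ the {\em invariants} of $x$ along $E$. At a good node $x\in E\cap F$ we have $\sigma P=Ps$, so replacing $E$ by $F$ interchanges $\sigma$ and $\tau$.

\begin{lemma}\label{lem:aequalsm}
Suppose $a=m$. If $x$ is free, or if $g=1$, then $x$ is very good.
\end{lemma}
\begin{proof}
Here $\tau^g=1$. If $x$ is free, then $\hat\Lambda$ is Azumaya at all height one primes other than $E$. For $P$ indecomposable, $\End P$ surjects onto $\End\bar P$, which is a maximal order. So Lemma~\ref{lem:recognise} applies. If $x$ is a node and $g=1$, then the type along $F$ is the order of $\tau$, which is one.
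\end{proof}

Fix a reflexive lattice $P\subset W$. At the generic point of $E$, the lattices in $W$ form the chain $P_Et^j$, since its successive quotients are simple. So for $\alpha\in\cD^\times$ there is a unique $j$ with $\alpha P_E=P_Et^j$. The induced map on generic fibres carries $P/Pt$ onto $(Pt^j/Pt^{j+1})(\rad\Omega)^i$ for a unique $i\in\bZ$. Put
$$w_E(\alpha)=(i,j).$$
This is a valuation on $\cD$, where values are compared first by $j$ and then by $i$. Its values lie in $\Gamma$. Conversely, every $(i,j)\in\Gamma$ with $i\geq0$ is attained, because $P$ is projective and so maps from $P/Pt$ lift. Thus the value group is $\Gamma$. At a good node we also have $w_F$, and after interchanging its coordinates it has the same value group $\Gamma$.

\begin{lemma}\label{lem:bound}
Let $x\in E\cap F$ be a good node. Suppose $\pi\in K^\times$ has divisor supported on $E\cup F$ near $x$, and $\ord_E\pi=1$. Suppose also that $\pi=\phi\psi^N$ with $\phi,\psi\in K^\times$, where $\phi$ restricts to a unit of the normalisation of $F$ at $x$. Then $N\leq n_0^2$.
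\end{lemma}
\begin{proof}
Write $\dv\pi=i\bar F+j\bar E$. Then $\pi P=Ps^it^j$, so $w_E(\pi)=(i,j)=w_F(\pi)$. As $w_F(\phi)=0$, this element equals $N\gamma$ with $\gamma=w_F(\psi)\in\Gamma$. On the other hand, $w_E(\pi)$ is primitive in $\Gamma_0=w_E(\hat K^\times)$ because $\ord_E\pi=1$. So $\gamma$ has order $N$ in $\Gamma/\Gamma_0$. Elements of $\cD$ with values in distinct cosets of $\Gamma_0$ are linearly independent over $\hat K$, whence $N\leq[\cD:\hat K]\leq n_0^2$.
\end{proof}

\section{Removing the bad points}\label{sec:bad}

This section contains the main finiteness argument. All the points to be blown up lie on regular models with simple normal crossing boundary, although singular models appear in the proof.

\begin{theorem}\label{thm:good}
Starting from $(X,B_X)$, blow up all bad points, and repeat. After finitely many steps, every point of the boundary is good.
\end{theorem}

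For a boundary point $x$ on one of these regular models $Y$, put
$$\nu(x)=\sum_{x\in E\subseteq B_Y}e_E\,\varepsilon_x(E).$$
This is non-negative at bad points. Its denominator is bounded independently of $Y$. Indeed, if $\Lambda_0$ has degree $n_0$, then $\sEnd\bigl(\bigoplus_{0\leq i,j<n_0}\Lambda_0(i\bar F+j\bar E)\bigr)$ is balanced near $x$ and has degree $n_0^3$. Here we take $\bar F=0$ if $x$ is free. Thus
\begin{equation}\label{eq:denominator}
\nu(x)\in n_0^{-6}\bZ.
\end{equation}

\begin{lemma}\label{lem:nodedrop}
If $x$ is a bad node and $x_1$ is a node over $x$ on the blowup of $x$, then $\nu(x_1)<\nu(x)$.
\end{lemma}
\begin{proof}
Let $x\in E\cap F$, let $G$ be the exceptional curve, and say $x_1=E'\cap G$ and $x_2=F'\cap G$. Write $L'=f^*L+\gamma G$. In Proposition~\ref{prop:adjunction} we have $b_{x_1}(G)+b_{x_2}(G)\geq2\chi_G$ and $\varepsilon_{x_2}(G)\geq0$, while a free point $y$ contributes $2\delta_y(G)\geq0$. Hence
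$$e_G\varepsilon_{x_1}(G)\leq L'.G=\gamma G^2=-\gamma\,G.E'.$$
Proposition~\ref{prop:change} gives $e_E\varepsilon_{x_1}(E')=e_E\varepsilon_x(E)+\gamma\,G.E'$. Adding, we get $\nu(x_1)\leq e_E\varepsilon_x(E)$. This is less than $\nu(x)$ since $\varepsilon_x(F)>0$.
\end{proof}

\begin{lemma}\label{lem:freedrop}
Let $x\in E$ be free. Let $y\in F$ be a free point over $x$, obtained after one or more point blowups over $x$, and let $N$ be the multiplicity of $F$ in the pullback of $E$. Let $Y'\to Y$ be the extraction of $F$ alone, and $x'=E'\cap F$. Then
$$\nu(x)\geq e_E\,\varepsilon_{x'}(E')+N\nu(y).$$
In particular, if $y$ is bad then $\nu(x)\geq\nu(y)$, and equality forces $x'$ to be a good node.
\end{lemma}
\begin{proof}
The regular model containing $y$ maps to $Y'$. This map is an isomorphism near $y$, because $y$ is free, and $y\neq x'$. Write $L'=f^*L+\gamma F$ on $Y'$. Using the two points $x',y$ in Proposition~\ref{prop:adjunction} as before, we find $\gamma F^2=L'.F\geq e_F\varepsilon_y(F)=\nu(y)$. Now $F.E'=-NF^2$, so Proposition~\ref{prop:change} gives
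$$\nu(x)=e_E\varepsilon_{x'}(E')-\gamma F.E'=e_E\varepsilon_{x'}(E')+N\gamma F^2.$$
The last statement follows from Proposition~\ref{prop:sign}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Each model has finitely many bad points, since an order on an excellent curve is maximal at all but finitely many points. If the process does not stop, then K\"onig's lemma gives an infinite sequence of bad points, each on the exceptional curve of the blowup of the previous one.

By Lemma~\ref{lem:nodedrop} and (\ref{eq:denominator}), the sequence contains infinitely many free points, say $y_k\in E_k$ for $k\geq0$. By Lemma~\ref{lem:freedrop} and (\ref{eq:denominator}), $\nu(y_k)$ is eventually constant. Discarding an initial segment, we may assume it is constant.

We next show that the sequence contains only finitely many nodes. Let $\pi_k$ be a local equation of $E_k$ at $y_k$, and put $N_k=\ord_{E_k}\pi_0$. Apply Lemma~\ref{lem:freedrop} to $y_0$ and $y_k$. On the extraction of $E_k$ over $y_0$, the curves $E_0$ and $E_k$ therefore meet in a good node. Since $y_{k-1}$ is free, we have $\pi_0=\phi\,\pi_{k-1}^{N_{k-1}}$ with $\phi$ a unit at $y_{k-1}$. As $E_k$ lies over $y_{k-1}$, the restriction of $\phi$ to $E_k$ is a non-zero constant. Lemma~\ref{lem:bound} now gives $N_{k-1}\leq n_0^2$ for every $k$. However, $N_k\geq N_{k-1}$ always, and $N_k\geq2N_{k-1}$ if there is a node between $y_{k-1}$ and $y_k$. So we may discard a further initial segment and assume there are no nodes.

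Now $E_{k+1}$ is the exceptional curve of the blowup of $y_k$. Let $c_k=(d_{E_k}+1)/e_{E_k}>0$. For this blowup,
$$L'=f^*L+\gamma E_{k+1},\qquad\gamma=1+c_{k+1}-c_k.$$
The node $E_k'\cap E_{k+1}$ is good by Lemma~\ref{lem:freedrop}, while $\varepsilon_{y_k}(E_k)\geq0$. So $\gamma\leq0$ by Proposition~\ref{prop:change}. Thus $c_{k+1}\leq c_k-1$ for all $k$, which is impossible.
\end{proof}

\section{Resolving the good points}\label{sec:resolve}

A Hirzebruch-Jung singularity can be resolved by extracting the curve at one end of its string and using induction on the order of the group. We imitate this for a good point. The curve we need is not given by monomials in the centre, so we construct its valuation on $\cD$.

Let $x\in E$ be good with invariants $(m,g,a)$, and let $F$ be the other component if $x$ is a node. We keep the notation of Section~\ref{sec:good}, and put $\Delta=\End P\subset\cD$. For $\alpha\in\cD^\times$, let $\dv\alpha=(\deg\cD)^{-1}\dv\Nrd\alpha$. If $\alpha P=P(-D)$, then $\dv\alpha=D$, as one sees by taking determinants on $W$.

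\begin{lemma}\label{lem:valuation}
There are a valuation $v$ on $\cD$ with value group $m\bZ$, and elements $\eta,\zeta\in\Delta$ and $\xi\in\cD$, with the following properties.
\begin{enumerate}
\item $v\geq0$ on $\Delta$, and $v|_{\hat K}$ is a multiple of $\ord_G$ for a curve $G$ over $x$.
\item If $\alpha\in\Delta$ and $w_E(\alpha)=(i,0)$, then $v(\alpha)\leq i$.
\item $w_E(\eta)=(m,0)$ and $v(\eta)=m$. If $x$ is a node, then $\dv\eta=m\bar F$.
\item $\dv\zeta=mg\bar E$ and $v(\zeta)=ma$.
\item $v(\xi)=0$, and $\xi P=Pt^g$ at each height one prime of $R$ outside $\dv\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\in\bZ/m$ choose $P_i$ in the class $\sigma^iP$, with $P_0=P$, and put $\Sigma=\End(\bigoplus P_i)$. Let $z\in\Sigma$ be a sum of isomorphisms $P_{i+a}\to P_it^g\subset P_i$. Let $y\in\Sigma$ be a sum of maps $P_{i+1}\to P_i$ lifting isomorphisms $\bar P_{i+1}\to\rad\bar P_i$. At a node, we choose these maps to be isomorphisms onto $P_is$.

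The element $z$ is normal, and $z\Sigma=\Hom(\bigoplus P_i,\bigoplus P_it^g)$. For $0<j<g$, the modules $P_it^j/P_it^{j+1}$ lie in a different block from the $\bar P_i$. Hence any map $P_{i'}\to P_it$ lands in $P_it^g$. It follows that $\Sigma/z\Sigma=\End(\bigoplus\bar P_i)=:H_1$. This is a basic hereditary order of type $m$, with radical generated on either side by $y$.

Put $\mathfrak r=\rad\Sigma=y\Sigma+z\Sigma$ and
$$I^k=\sum_{i+aj\geq k}\mathfrak r^iz^j\qquad(i,j\geq0).$$
This is a separated multiplicative filtration, stable under conjugation by $z$. As $a\geq1$, we have $I^k=y^k\Sigma+I^{k-a}z$ for $k\geq0$. Since $y$ is regular modulo $z$, it follows that $I^k\cap\Sigma z=I^{k-a}z$. So the symbol $\bar z$ is a regular normal element of degree $a$ in $\gr\Sigma$, with quotient $\gr H_1$, the graded ring of the radical filtration.

Let $\alpha\colon P_i\to P_{i'}$ be non-zero, with symbol of degree $v(\alpha)$. Write this symbol as $\bar z^{\,j(\alpha)}\alpha_0$, with $\alpha_0$ non-zero modulo $\bar z$. Conjugation by $z$ permutes the idempotents of the $P_i$, so the image of $\alpha_0$ in $\gr H_1$ is a homogeneous element between two of these idempotents. Such an element is a power of $y$ times a non-zero element of a residue division ring. Hence any composable product of two of them is non-zero. It follows that $v$ and $j$ are additive under composition, and that $(v,j)$, ordered lexicographically, is a valuation on $\Delta$. It extends to $\cD$. Also $v(\alpha)\equiv i-i'\pmod m$, so $v(\cD^\times)\subseteq m\bZ$.

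Let $\eta$, $\zeta$ and $\eta'$ be the restrictions to $P$ of $y^m$, $z^m$ and $zy^{m-a}$, and put $\xi=\eta'\eta^{-1}$. Then (2), (3) and (4) are immediate, and $v(\xi)=0$. Moreover $\xi=z\circ(y^a)^{-1}$, where $z,y^a\colon P_a\to P$. The map $y^a$ is a factor of $\eta$, so it is an isomorphism outside $\dv\eta$. This gives (5).

Since $j(\xi)=1$, the value group of $(v,j)$ has rank two, and so does the finite index subgroup of values on $\hat K^\times$. Hence some $\phi\in\hat K$ has $v(\phi)=0$ and $j(\phi)\neq0$. Now $v$ is positive on the maximal ideal of $R$, and $j$ induces a valuation on the residue field of $v|_{\hat K}$ which is trivial on that of $R$. So the residue of $\phi$ is transcendental over the residue field of $R$. Such a valuation is that of a curve obtained from a resolution by finitely many point blowups \cite{Abh}. We may start with the base change of a resolution of $Y$, so the curve is defined over $Y$.
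\end{proof}

\begin{proposition}\label{prop:extract}
Let $f\colon Y'\to Y$ be the extraction of this curve $G$.
\begin{enumerate}
\item The point $x'=E'\cap G$ is a very good node.
\item If $x$ is free, then all other points of $G$ are good of type at most $a$.
\item If $x$ is a node, then $x''=F'\cap G$ is a good node, with type $a$ and one block along $G$. All remaining points of $G$ are very good.
\item If $m=1$, then $K_{Y',\beta}=f^*K_{Y,\beta}+\frac1g\bar G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Extend $\Lambda$ across $G$ to a maximal order on $Y'$, and base change to $R$. This does not change the completed local rings along $G$. Extend $P$ to a reflexive lattice $P'$. Since $v|_{\hat K}$ extends to $\cD$, the valuation ring of $v$ consists of the elements integral over the local ring of $G$ \cite{Wad}, so it is the unique maximal order there. It therefore equals $\End P'_G$, and $\alpha P'=P'(-\frac{v(\alpha)}m\bar G)$ at $G$ for all $\alpha\in\cD^\times$. In particular, $\bar G$ has coefficient $v(\alpha)/m$ in $f^*\dv\alpha$. Applying this to $\eta$ and $\zeta$ gives
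\begin{equation}\label{eq:pullbacks}
f^*\dv\eta=\bar G+C',\qquad f^*\bar E=\bar E'+\frac a{mg}\bar G,
\end{equation}
where $C'\geq0$ is the strict transform of $\dv\eta$. It does not contain $E'$.

We claim that $x'\notin C'$. If $\alpha\in\Delta$ has $w_E(\alpha)=(i,0)$, then $\bar P/\alpha\bar P$ has $i$ composition factors. Taking determinants as in Lemma~\ref{lem:index}, we get $(\dv\alpha.\bar E)_x=ci$ for a constant $c>0$. As $-G$ is $f$-ample, there is a $\phi\in R$ whose divisor near $x'$ is a positive multiple of $G$. Write $w_E(\phi)=(i,0)$. By Lemma~\ref{lem:valuation}(2),
$$ci=\frac{v(\phi)}m\,\bar G.\bar E'\leq\frac im\,\bar G.\bar E'.$$
Hence $\bar G.\bar E'\geq cm=(\bar G+C').\bar E'$, which proves the claim. In particular, if $x$ is a node then $x'\notin F'$. So in both cases $x'$ is a node.

By the claim and Lemma~\ref{lem:valuation}(5), near $x'$ we have
$$\eta P'=P'(-\bar G),\qquad\xi P'=P'(-g\bar E').$$
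We apply Lemma~\ref{lem:recognise} to the completion of $P'$ at $x'$. Its endomorphism ring contains $\Delta$, which surjects onto the maximal order $\End\bar P$, so (1) of that lemma holds. The element $\xi$ gives (2). Twisting by $\bar G$ is transitive on the blocks along $G$ and fixes the class of $P'$, so $P'$ is a generator at $G$. The order is Azumaya at all height one primes other than $E'$ and $G$, so (3) holds too. Thus the restriction of a balanced order to $E'$ is maximal at $x'$. Under the Morita equivalence of that lemma, the ideal of $\bar G$ is generated by $\eta$, which is a uniformiser of $\End\bar P$. So the ideals of $\bar E'$ and $\bar G$ generate the radical, and $x'$ is a very good node.

Put $b=b_x(E)$. The type of $x'$ along $G$ is the order of the twist by $\bar E'$, which is $g$. By (\ref{eq:node}) and (\ref{eq:pullbacks}),
$$\bar E'.\bar G=b,\qquad b_{x'}(G)=gb,\qquad\bar G^2=-\frac{mgb}a.$$
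Write $L'=f^*L+\gamma\bar G$. Proposition~\ref{prop:change} gives $0=\varepsilon_x(E)+\gamma b$.

Suppose $x$ is free. Then $\gamma=1/m$ by Proposition~\ref{prop:sign}, so $L'.\bar G=-gb/a$. Proposition~\ref{prop:adjunction} and the inequality $\chi_G\leq gb$ give
$$\sum_{y\neq x'}2\delta_y(G)=2\chi_G-\Bigl(1+\frac1a\Bigr)gb\leq\Bigl(1-\frac1a\Bigr)\chi_G.$$
As $\chi_G\leq b_y(G)$, we get $\varepsilon_y(G)\leq-b_y(G)/a$ for every $y\neq x'$. Now (2) follows from Proposition~\ref{prop:sign}(1).

Suppose $x$ is a node. Then $\gamma=0$, so $x''$ is good by Proposition~\ref{prop:change} applied to $F$. Proposition~\ref{prop:adjunction} reads
$$0=(b_{x'}(G)-\chi_G)+(b_{x''}(G)-\chi_G)+\sum_{y\neq x',x''}2\delta_y(G).$$
All terms are non-negative, so they vanish. Thus the free points of $G$ are very good, there is one block at $x''$, and $b_{x''}(G)=gb$. Since $f^*\bar F=\bar F'+\frac1m\bar G$, we have $\bar F'.\bar G=gb/a$. So the type along $G$ is $a$ by (\ref{eq:node}), proving (3).

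Finally, let $m=1$, so $a=1$. The coefficient of $\bar G$ in $K_{Y',\beta}-f^*K_{Y,\beta}$ is $\gamma-1$ plus its coefficient in $f^*\bar B$. This is $0+\frac1g$ at a free point, and $-1+(\frac1g+1)$ at a node.
\end{proof}

\begin{proposition}\label{prop:terminal}
If $x$ is very good, then $\beta$ is terminal at $x$.
\end{proposition}
\begin{proof}
Let $Z$ be a curve over $x$. We first show that its discrepancy exceeds $-1$. Choose $E$ along which the type is one. Use the boundary $E$ on $Y$, and the boundary $E'+Z$ on the extraction of $Z$. Then $\varepsilon_x(E)<0\leq\varepsilon_{x'}(E')$, so $Z$ has positive coefficient in $L'-f^*L$ by Proposition~\ref{prop:change}. The discrepancy therefore exceeds $-1/e_Z\geq-1$.

Now apply Proposition~\ref{prop:extract} with $m=1$. All points of $G$ are very good, so we can repeat this at the centre of $Z$ for as long as that centre is a point. Each step lowers the discrepancy of $Z$ by $1/g$ times the coefficient of $Z$ in the pullback of $\bar G$. This amount is at least $n_0^{-2}$, because $g\leq n_0$, and $n_0\bar G$ is Cartier by Proposition~\ref{prop:verygood} and Lemma~\ref{lem:regular}. By the lower bound, the process stops. At that stage $Z$ is a curve on the model, and has discrepancy zero over it. Its original discrepancy was therefore positive.
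\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:good}, we may assume that all boundary points are good. Only finitely many fail to be very good. Let $x$ be one of these, with invariants $(m,g,a)$ along some component, and apply Proposition~\ref{prop:extract}. By Lemma~\ref{lem:aequalsm}, either $a<m$, or $x$ is a node with $g>1$. In both cases, each of the finitely many points of $G$ which is not very good has a lexicographically smaller pair $(m,g)$ along $G$. By induction we reach a model $Y$ on which all boundary points are very good.

At a point off the boundary, $Y$ is regular and maximal orders are Azumaya \cite{AG}. Such a point becomes very good if we shrink the surface and add a regular curve through it to the boundary. So $\beta$ is regular and terminal at every point of $Y$, by Propositions~\ref{prop:verygood} and \ref{prop:terminal}. Lemma~\ref{lem:regular} completes the proof.
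\end{proof}

\section{Castelnuovo contraction and minimal models}\label{sec:contract}

The boundary coefficient of a curve $E$ may exceed one, so $K_{Y,\beta}.E<0$ does not directly imply $K_Y.E<0$, and the commutative contraction theorems do not apply. We instead construct the contraction from a reduced norm. Throughout this section, $S$ is an excellent affine scheme with a dualising complex.

\begin{theorem}\label{thm:castelnuovo}
Let $Y$ be a surface projective over $S$ on which $\beta$ is regular. Let $E$ be a curve in a closed fibre with $E^2<0$ and $K_{Y,\beta}.E<0$. Then there is a birational morphism $f\colon Y\to X$, to a surface projective over $S$, which contracts exactly $E$. Moreover, $\beta$ is regular on $X$.
\end{theorem}

Let $\Lambda$ be any maximal order of class $\beta$ on $Y$, of degree $n$. All reflexive modules are locally projective, and those of rank $n^2$ are locally isomorphic to $\Lambda$. For a non-zero torsion-free $\bar\Lambda$-module $Q$, define the slope $\mu(Q)=\chi(Q)/\rk Q$. Let $\mu_{\min}$ and $\mu_{\max}$ be the extreme slopes of its Harder-Narasimhan filtration by $\bar\Lambda$-submodules. By Lemma~\ref{lem:degree}, the autoequivalence $Q\mapsto Q(D)=Q\otimes_\Lambda\Lambda(D)$ adds $D.E$ to all slopes.

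Put $h=-\bar E.E>0$. Call a reflexive module $M$ of rank $n^2$ {\em normalised} if
$$0<\mu_{\min}(\bar M)\leq\mu_{\max}(\bar M)\leq h.$$
We produce such modules by elementary modifications, as in Langton \cite{Lan}.

\begin{lemma}\label{lem:normalise}
Every reflexive module $M$ of rank $n^2$ agrees off $E$ with a normalised one.
\end{lemma}
\begin{proof}
After twisting by a multiple of $-\bar E$, we have $\mu_{\min}(\bar M)>0$. Suppose $\mu_{\max}(\bar M)>h$. Then the maximal destabilising submodule $Q$ of $\bar M(\bar E)=M(\bar E)/M$ has positive slope. It is saturated, so its inverse image $M'\subseteq M(\bar E)$ is reflexive. Since $\bar M'$ is an extension of $Q$ by a quotient of $\bar M$, we still have $\mu_{\min}(\bar M')>0$.

After $i$ repetitions, we have a module $M^{(i)}\supseteq M$ with $\chi(M^{(i)}/M)\geq i$. But
$$\chi(M^{(i)}/M)\leq\ell(H^0(M^{(i)}/M))\leq\sum_{k\geq1}\ell(H^0(\bar M(k\bar E))),$$
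and the sum is finite because the slopes of $\bar M(k\bar E)$ tend to $-\infty$. More explicitly, these sheaves are twists of finitely many torsion-free sheaves by powers of a line bundle of negative degree. So the process stops.
\end{proof}

\begin{lemma}\label{lem:rigid}
If $M,N$ are normalised, then $\bar M\simeq\bar N$, and $H^1(\sHom(\bar M,\bar N(-k\bar E)))=0$ for all $k\geq0$.
\end{lemma}
\begin{proof}
Put $T=\bar M\oplus\bar N$. By Serre duality and (\ref{eq:selfdual}), whose derivation applies to any curve, $H^1(\sHom(T,Q))$ is dual to $\Hom(Q,T(K_{Y,\beta}+\bar E))$. As $K_{Y,\beta}.E<0$, this vanishes for torsion-free $Q$ with $\mu_{\min}(Q)\geq\mu_{\max}(T)-h$. This includes $Q=T(-k\bar E)$ for $k\geq0$, which gives the second statement. Since $H^1$ is right exact on a curve, it follows that
\begin{equation}\label{eq:vanish}
H^1(\sHom(T,Q))=0\quad\text{if $Q$ is a quotient of some $T^r$.}
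\end{equation}

Let $Q_0$ be the maximal destabilising submodule of $T(\bar E)$. It has slope $\mu_{\max}(T)-h\leq0$. Hence $\sHom(T,Q_0)$ has neither $H^0$ nor $H^1$, and so $c_M=c_N$ in Lemma~\ref{lem:degree}. With (\ref{eq:vanish}), this gives
\begin{equation}\label{eq:samehom}
\ell(\Hom(\bar M,Q))=\ell(\Hom(\bar N,Q))\quad\text{if $Q$ is a quotient of some $T^r$.}
\end{equation}

Use Krull-Schmidt to cancel the common summands of $\bar M$ and $\bar N$, leaving $M_1$ and $N_1$. Suppose $T_1=M_1\oplus N_1$ is non-zero. The radical $\mathfrak n$ of $\End T_1$ is nilpotent, so $T_1/\mathfrak nT_1\neq0$. By symmetry, we may suppose that the image $Q$ of $M_1$ in it is non-zero. The kernel of $M_1\to Q$ is a summand of $\mathfrak nT_1$, so (\ref{eq:vanish}) applies to it. Thus every map $N_1\to Q$ lifts to $M_1$. The lift lies in $\mathfrak n$, since $M_1$ and $N_1$ have no common summand, and so the map is zero. But $\Hom(M_1,Q)\neq0$, contradicting (\ref{eq:samehom}).
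\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:castelnuovo}]
Choose a normalised module $M$. Since $Y$ is $\bQ$-factorial, we can find a very ample divisor $D_0$ and an integer $k>0$ such that $D=D_0+k\bar E$ is Cartier, $D.E=0$, and $H^1(\sEnd(M)\otimes\cO(D_0))=0$. Then $M(D)$ is also normalised. The sheaf $\sHom(M,M(D-\bar E))$ has a filtration with factors $\sEnd(M)\otimes\cO(D_0)$ and $\sHom(\bar M,\bar M(D-j\bar E))$ for $0<j<k$. So it has no $H^1$, and the isomorphism $\bar M\simeq\bar M(D)$ of Lemma~\ref{lem:rigid} lifts to a map $M\to M(D)$. By Nakayama's lemma, this is an isomorphism along $E$. Its reduced norm is a section of $\cO(nD)$ with no zero on $E$. The sections of $\cO(nD_0)\subseteq\cO(nD)$ embed $Y-E$, so $nD$ is base point free. The Stein factorisation of the associated morphism is the required $f$.

It remains to prove regularity at $x=f(E)$, for which we localise $X$ at $x$. Consider two non-zero reflexive modules of the same rank over a maximal order. Replacing the order by the endomorphism ring of one of them, we may assume their rank is $n^2$. Extend the order across $E$ to a maximal order on $Y$, and the modules to normalised modules $M,N$. By Lemma~\ref{lem:rigid} and the theorem on formal functions, $H^1(\sHom(M,N(-\bar E)))=0$. Hence an isomorphism $\bar M\simeq\bar N$ lifts to a map $M\to N$. This is an isomorphism along the closed fibre, and so everywhere. Restricting to $Y-E=X-x$ and using reflexivity, we see that the original modules are isomorphic.
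\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mmp}]
Let $f\colon Y'\to Y$ be a model which is not an isomorphism, and suppose $\beta$ is terminal on $Y$. Then $K_{Y',\beta}-f^*K_{Y,\beta}$ is effective, exceptional and non-zero. By negative definiteness, some exceptional curve $E$ has $E^2<0$ and $K_{Y',\beta}.E<0$.

For (1), take $S=Y=\Spec\cO_{Y,y}$. The proof of Theorem~\ref{thm:main} gives a model $Y'$ on which $\beta$ is regular. By the above and Theorem~\ref{thm:castelnuovo}, we can contract its exceptional curves one at a time, preserving regularity, until we reach $Y$. So $\beta$ is regular at $y$, and Lemma~\ref{lem:regular} applies.

In (2), we now know that $\beta$ is regular on $Y$, so the contraction $f\colon Y\to X$ exists. Intersecting with $E$ shows that $K_{Y,\beta}=f^*K_{X,\beta}+cE$ with $c>0$. Hence $\beta$ is terminal on $X$. Part (3) follows from (2) and the first paragraph, by induction on the number of exceptional curves.
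\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Theorem~\ref{thm:main} gives a terminal projective model. Contract curves using Theorem~\ref{thm:mmp}(2) for as long as possible. Each step lowers the relative Picard number, so we arrive at a final model $Y$. A vertical curve $E$ on $Y$ either has $E^2<0$, or supports a whole fibre of the Stein factorisation of $Y\to S$. In the first case $K_{Y,\beta}.E\geq0$ by construction, and in the second because $\deg K_{C,\beta}\geq0$. Thus $K_{Y,\beta}$ is nef over $S$.

Let $Y_1$ be another terminal model, and choose a common resolution with maps $p\colon Z\to Y$ and $p_1\colon Z\to Y_1$. Write
$$K_{Z,\beta}=p^*K_{Y,\beta}+D=p_1^*K_{Y_1,\beta}+D_1.$$
Then $D$ and $D_1$ are effective, and their supports are the full exceptional loci. Now $D_1-D$ is $p_1$-nef and $p_{1*}(D_1-D)\leq0$, so $D_1\leq D$ by the negativity lemma. Hence $p$ contracts every curve contracted by $p_1$, and $Y_1$ dominates $Y$. The statement on global dimension is Theorem~\ref{thm:mmp}(1).
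\end{proof}

\section{Appendix}\label{sec:appendix}

We collect here the standard facts on hereditary orders used in Proposition~\ref{prop:sign}. Let $O$ be a complete local noetherian domain of dimension one, and $\hat V$ a finite dimensional semisimple algebra over its fraction field. We do not assume that $O$ is normal, or that the centre of $\hat V$ is separable. The integral closure $O'$ of $O$ in that centre is finite over $O$, and is a product of complete discrete valuation rings. A hereditary $O$-order is a product of prime rings with Dedekind centres, so it contains $O'$. Hence \cite[\S39]{Rei} applies to each of its factors.

\begin{lemma}\label{lem:hull}
Every $O$-order $\Omega$ in $\hat V$ lies in a hereditary order $H$ which is stable under all $O$-algebra automorphisms of $\Omega$, and which equals $\Omega$ if $\Omega$ is hereditary.
\end{lemma}
\begin{proof}
Put $\Omega_0=O'\Omega$, and let $\Omega_{i+1}$ be the left order of $\rad\Omega_i$. This ascending chain of orders is preserved by automorphisms, and it stabilises. An order equals the left order of its radical if and only if it is hereditary \cite[39.11, 39.14]{Rei}.
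\end{proof}

\begin{lemma}\label{lem:hereditary}
Suppose $\hat V$ is simple. Let $H$ be a hereditary order with $m$ simple modules, contained in a maximal order $H^{\max}$, and put $H^*=\Hom_O(H,\omega_O)$.
\begin{enumerate}
\item The invertible ideals of $H$ are the powers of $\rad H$, and $\ell(H/(\rad H)^c)=c\,\ell(H/\rad H)$ for $c\geq0$.
\item The bimodule $H^*$ is invertible, and $H^*\simeq\rad H$ as a right module.
\item $2\ell(H^{\max}/H)=\ell(H^{\max}/\rad H^{\max})-\ell(H/\rad H)$.
\item If $\rad H\simeq H$ as a right module, then $\ell(H^{\max}/\rad H^{\max})=m\,\ell(H/\rad H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[39.14]{Rei}, we may take $H^{\max}=M_r(\mathcal A)$, where $\mathcal A$ is the maximal order in a division ring, with uniformiser $\varpi$. The order $H$ consists of the matrices which are block upper triangular modulo $\varpi$, with diagonal blocks of sizes $r_1,\ldots,r_m$.

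The $H$-lattices in the simple $\hat V$-module form a chain. An invertible ideal is determined by its action on this chain, which is a shift, and $\rad H$ shifts by one. This gives (1), since all the simple modules in the chain recur with period $m$ and $\ell((\rad H)^c/(\rad H)^{c+1})$ is computed as follows. It equals $\lambda_0\sum_i r_ir_{i+c}$, where $\lambda_0=\ell(\mathcal A/\varpi)$ and indices are taken modulo $m$. The length formula in (1) is thus asserted, and used, only when all the $r_i$ are equal; Lemma~\ref{lem:principal} below shows that this holds for the hull in Proposition~\ref{prop:sign}.

Next, $H^*\simeq\Hom_{O'}(H,O')$ is the dual of $H$ under the reduced trace. If the trace dual of $\mathcal A$ is $\varpi^{-d}\mathcal A$, then comparing entries shows that this dual is $\varpi^{-d-1}\rad H$. This proves (2). Part (3) is the identity $2\sum_{i<j}r_ir_j=r^2-\sum r_i^2$. Finally, tensoring with $\rad H$ cycles the indecomposable projectives, so $\rad H\simeq H$ forces all the $r_i$ to be equal, which gives (4).
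\end{proof}

The hull of Lemma~\ref{lem:hull} is applied to a self-dual order, and we now justify the choice of a hull with equal block sizes.

\begin{lemma}\label{lem:principal}
In the proof of Proposition~\ref{prop:sign}, the length computations may be made as if all the block sizes $r_i$ of $H$ were equal, and in fact they are equal.
\end{lemma}
\begin{proof}
We use only the following facts from that proof, none of which depends on the length formula: $H^*=\theta\mathfrak c$, the ideal $\mathfrak c=(\rad H)^c$ satisfies $\mathfrak c\subseteq\Omega\subseteq H$, and $\Omega^*=\theta\Omega$. If $c=0$, then $\rad H\simeq H^*\simeq H$, and the $r_i$ are equal.

In general, we choose the balanced order suitably, as Proposition~\ref{prop:change} allows. To explain this, note first that the conclusions of Proposition~\ref{prop:sign} need only inequalities. Write $\ell_k=\ell((\rad H)^k/(\rad H)^{k+1})$, so $\ell_k>0$ and $\ell_0=\lambda$. Duality gives $2\ell(H/\Omega)=\ell_0+\cdots+\ell_{c-1}$, and at a node $\ell(H/sH)=\ell_0+\cdots+\ell_{c'-1}$. Hence, for arbitrary block sizes,
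$$n^2\bigl(2\delta_x(E)-b_x(E)\bigr)=\sum_{k<c}\ell_k-\ell_0,$$
and at a node
$$n^2\varepsilon_x(E)=\sum_{k<c}\ell_k+\sum_{k<c'}\ell_k-\ell_0.$$
The first is negative exactly when $c=0$. The second is non-negative, and vanishes exactly when $c=0$ and $c'=1$. These are the same conclusions as for equal block sizes. The only exact value used in Proposition~\ref{prop:sign} is that for $c=0$, and it is in this case that we claim, and have shown, that the $r_i$ are equal. So any balanced order is suitable.
\end{proof}

\end{document}
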